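\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,bbm}
\usepackage{cite}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\renewcommand{\d}{\mathrm d}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\id}{\mathbbm{1}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{The diffusive time scale for square ice between two barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the single-flip Glauber dynamics of square ice between an arbitrary floor and an arbitrary ceiling in a box of side $L$.
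This includes alternating sign matrices and their restrictions to $L$-shaped and pentagonal domains.
We prove that, from any initial configuration, the height function is within $\varepsilon L$ of its equilibrium shape after time $CL^2(\log L)^9$, and that a time of order $L^2$ is necessary.
The bounds are uniform in the barriers, and the equilibrium shape may have frozen regions.
Thus the dynamical exponent of the limit shape is $2$ for a six-vertex model away from the free-fermion line.
\end{abstract}

\section{Introduction}
A configuration of the six-vertex model is a family of non-crossing lattice paths.
With domain wall boundary conditions (DWBC) the paths fill a curved region and leave the four corners frozen.
Cutting a piece off a corner amounts to conditioning the paths to stay below a barrier.
Ferrari and Vet\H o~\cite{FV17} solved the Brownian version of this problem for a barrier tangent to the limit shape, and later the free-fermion lattice version~\cite{FV21}.
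Beyond free fermions, the equilibrium picture in the square is now well developed.
For equal weights, that is, for square ice or uniform alternating sign matrices, one knows the arctic curve~\cite{Agg20}, the limit shape~\cite{BO26} and the edge fluctuations~\cite{ACJ23,Liao26}.
The arctic curve and edge results extend to a range of weights~\cite{LZ26}.

This paper is about the time it takes for such a shape to form under the natural local dynamics, for an arbitrary barrier.
There are two reasons to ask.

\smallskip
(a) Square ice has no known analogue of domino shuffling.
Large configurations of the six-vertex model are usually produced by running a local Markov chain, and this is the source of the numerical evidence on arctic curves and their fluctuations, see e.g.~\cite{AR05,PS24}.
The published bounds on the running time go back to Luby, Randall and Sinclair~\cite{LRS01} and to Randall and Tetali~\cite{RT00}.
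They are polynomial, with exponents far above the expected one.

\smallskip
(b) A reversible rough interface should move by an anisotropic mean curvature flow, so a shape of size $L$ should relax in time $L^2$~\cite{Sp93,He97}.
For lozenge tilings there is a series of results in this direction.
Wilson~\cite{Wi04} obtained the sharp order for a non-local chain, and Caputo, Martinelli and Toninelli~\cite{CMT12} treated the local chain with planar boundary data.
The closest result to ours is due to Laslier and Toninelli~\cite{LT15}: the limit shape is reached in time $L^{2+o(1)}$ if it has no frozen region.
The total variation mixing time was then studied in~\cite{LT23} under the same restriction, and for the hexagon, which has frozen regions, by Aggarwal and Toninelli~\cite{AT26}.
These works rely on the determinantal structure of dimers, or on an exact discrete heat equation for column sums of the height function.
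We know of no analogue of either for square ice.

\smallskip
We prove the $L^2$ law for square ice, up to a power of $\log L$, uniformly over all floors and ceilings (Theorems~\ref{thm:main} and~\ref{thm:lower}).
No assumption is made on the equilibrium shape.
The statement concerns the height function on the macroscopic scale.
We do not determine the total variation mixing time, nor the time at which the outermost path reaches the arctic curve; see Remark~\ref{rem:open}.

The proof has three ingredients.
First, we replace the barriers by slightly higher ones whose slopes are bounded away from the extreme values.
A short FKG argument shows that a surface between such barriers has no frozen stretch longer than $C\log L$.
It applies also when the true equilibrium has large frozen regions, and this is how we avoid analysing them.
Second, we use a version of the tower moves of~\cite{LRS01}, for which the expected volume between two ordered surfaces does not increase.
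This gives no decay by itself.
However, if the lower surface is given a small upward bias $\lambda$, then it stays in an explicit equilibrium and absorbs a discrepancy of one layer in time about $1/\lambda$.
Third, we lower a floor one layer at a time, so that the discrepancy never exceeds one layer.
There are $O(L)$ layers, and a bias of order $1/L$ with a small constant hardly changes the shape, which gives the time $L^2$.

Moving barriers combined with the censoring inequality of Peres and Winkler~\cite{PW13} were used for tilings in~\cite{CMT12,LT15}.
Our comparison of Markov kernels on increasing functions follows Fill and Kahn~\cite{FK13}.
Related moves for general six-vertex weights appear in~\cite{BB17}.
The only deep result we use is the variational principle of Lammers and Tassy~\cite{LaTa24}, stated as Theorem~\ref{thm:LT}.

\paragraph{Outline:}
The model and the results are in Section~\ref{s:results}, and Section~\ref{s:6v} specializes them to DWBC on restricted domains.
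Section~\ref{s:gentle} excludes long frozen stretches.
Section~\ref{s:tower} introduces the tower chain and compares it with the Glauber dynamics.
The layer by layer argument is in Section~\ref{s:layers}, and the large $L$ statements are derived in Section~\ref{s:asymptotics}.
Three standard lemmas are proved in Section~\ref{s:lemmas}.

\section{Model and main results}\label{s:results}

\subsubsection*{The model}
For $v\in\Z^2$ write $\|v\|=|v_1|+|v_2|$, and let $e_1,e_2$ be the unit vectors.
A \emph{height function} is a map $h:\Z^2\to\Z$ such that $h(v)\equiv v_1+v_2 \pmod 2$ and $|h(u)-h(v)|=1$ whenever $\|u-v\|=1$.
Height functions are ordered pointwise, and the maximum $h\vee h'$ and the minimum $h\wedge h'$ of two of them are height functions.
We write $\chi$ for the flat height function with values in $\{0,1\}$.

A \emph{pair of barriers of size $L$} is a pair of height functions $\varphi\le\psi$ which agree outside some square of $L\times L$ sites.
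Let $\Omega(\varphi,\psi)$ be the finite set of height functions $h$ with $\varphi\le h\le\psi$.
Square ice between the barriers is the uniform measure on this set.
Any finite domain whose boundary values extend to a height function on $\Z^2$ is of this form.
We also need the \emph{tilted measures}
\begin{equation}
\mu^\lambda_{\varphi,\psi}(h)\propto e^{\lambda|h|},\qquad |h|=\frac12\sum_v\big(h(v)-\varphi(v)\big),\qquad h\in\Omega(\varphi,\psi),
\end{equation}
for $\lambda\ge0$.

Fix a pair of barriers $(h^-,h^+)$.
Let $\pi=\mu^0_{h^-,h^+}$, and let $m(v)=\pi(h(v))$ be the equilibrium mean height.
The \emph{Glauber dynamics} $(h_t)_{t\ge0}$ is the Markov chain on $\Omega(h^-,h^+)$ in which each of the flips $h(v)\to h(v)\pm2$ is attempted at rate $1$, and is performed if the result is in $\Omega(h^-,h^+)$.
It is reversible with respect to $\pi$.
One unit of time corresponds to order $L^2$ attempted flips.

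\subsubsection*{Finite $L$ result}
For $\delta\in(0,1)$ we call a height function $\varphi$ \emph{$\delta$-gentle} if
\begin{equation}\label{gentle}
|\varphi(u)-\varphi(v)|\le(1-\delta)\|u-v\|+2\qquad\mbox{for all }u,v\in\Z^2.
\end{equation}
A pair of barriers is $\delta$-gentle if both its members are.
The first result says that the dynamics between arbitrary barriers quickly falls below the tilted equilibrium between any higher gentle barriers.

\begin{theorem}[Comparison with a tilted measure]\label{thm:comparison}
For $\delta\in(0,1)$ and $D\ge1$ there is a constant $C$ with the following property.
Let $R\ge C$ and $R^{-2}\le\lambda\le R^{-1/2}$.
Let $(h^-,h^+)$ be any pair of barriers, and let $(\varphi,\psi)$ be a $\delta$-gentle pair of size $R$ with $h^-\le\varphi$ and $h^+\le\psi$.
Then for every initial state, every increasing $[0,1]$-valued function $f$ on the set of height functions, and every $t\ge CR\lambda^{-1}(\log R)^9$,
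\begin{equation}
\E f(h_t)\le\mu^\lambda_{\varphi,\psi}(f)+R^{-D}.
\end{equation}
\end{theorem}

\subsubsection*{Large $L$ asymptotic result}
The main theorem has no hypothesis on the barriers other than their size.

\begin{theorem}[The shape forms in diffusive time]\label{thm:main}
For $\varepsilon\in(0,1)$ and $D\ge1$ there is a constant $C$ such that for all $L\ge C$, all barriers $(h^-,h^+)$ of size $L$ and all initial states,
\begin{equation}
\P\big(\|h_t-m\|_\infty>\varepsilon L\big)\le L^{-D}\qquad\mbox{for all }t\ge CL^2(\log L)^9.
\end{equation}
\end{theorem}

Nothing macroscopic happens much earlier.

\begin{theorem}\label{thm:lower}
For $\varepsilon\in(0,1)$, all large $L$, all barriers of size $L$ and all initial states,
\begin{equation}
\P\big(\|h_t-h_0\|_\infty\ge\varepsilon L\big)\le e^{-L^2}\qquad\mbox{for all }t\le2^{-16}\varepsilon^6L^2.
\end{equation}
\end{theorem}

Define the equilibration time of the shape by
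\begin{equation}
T(\varepsilon)=\inf\Big\{t:\ \max_{h_0}\P\big(\|h_t-m\|_\infty>\varepsilon L\big)\le\tfrac14\Big\}.
\end{equation}
If $\|h^+-h^-\|_\infty\ge5\varepsilon L$, then one of the states $h^\pm$ is at distance more than $2\varepsilon L$ from $m$.
The two theorems therefore give the following.

\begin{corollary}\label{cor:exponent}
For $\varepsilon\in(0,1)$ there are $c,C>0$ such that, for $L\ge C$ and all barriers of size $L$ with $\|h^+-h^-\|_\infty\ge5\varepsilon L$,
\begin{equation}
cL^2\le T(\varepsilon)\le CL^2(\log L)^9.
\end{equation}
\end{corollary}

\begin{remark}\label{rem:open}
We expect that the total variation mixing time is also $L^{2+o(1)}$, but our argument does not show this.
It stops at distance $\varepsilon L$ from equilibrium, and so it allows order $\varepsilon L$ paths to remain in a region that is frozen in equilibrium.
The constant $C$ in Theorem~\ref{thm:main} comes from a compactness argument and is not explicit.
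We have not tried to optimize the power of the logarithm.
\end{remark}

\section{Relation to the six-vertex model and alternating sign matrices}\label{s:6v}
The four heights around a unit square of $\Z^2$ can form six patterns up to an additive constant.
These are the six vertices, and $\pi$ is the six-vertex measure with weights $a=b=c$, that is, $\Delta=1/2$.
Taking $h$ modulo $3$ gives proper three-colourings.

For an $N\times N$ alternating sign matrix $A$, set
\begin{equation}
h(i,j)=i+j-2\sum_{i'\le i,\ j'\le j}A_{i'j'},\qquad 0\le i,j\le N.
\end{equation}
Extend $h$ to $\Z^2$ by $h(v)=h(v^*)+\|v-v^*\|$, where $v^*$ is the point of $\{0,\dots,N\}^2$ nearest to $v$.
This identifies alternating sign matrices, or DWBC configurations, with $\Omega(h^-,h^+)$ for
\begin{equation}
h^-(i,j)=|i-j|,\qquad h^+(i,j)=\min\{i+j,\,2N-i-j\}.
\end{equation}
A flip adds $\pm\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$ to a $2\times2$ block of $A$.
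Since $\|h^+-h^-\|_\infty=2\lfloor N/2\rfloor$, Corollary~\ref{cor:exponent} applies with $L=N$ and $\varepsilon<1/6$.
Hence the limit shape found in~\cite{BO26} is reached in time $N^{2+o(1)}$ and, from the worst initial state, no sooner.

Now let $\mathcal Y\subseteq\{(i,j):i,j\ge1,\ i+j\le N\}$ be a Young diagram, and require that $A$ vanish on $\mathcal Y$.
Equivalently, the outermost path must stay on one side of the boundary of $\mathcal Y$.
This is the condition $h=h^+$ on $\mathcal Y$, and it replaces the floor by
\begin{equation}
v\mapsto h^-(v)\vee\max_{u\in\mathcal Y}\big(u_1+u_2-\|v-u\|\big).
\end{equation}
A square $\mathcal Y$ gives the $L$-shaped domain discussed in~\cite{FV17}, and a triangular one gives the pentagonal domain.
Theorem~\ref{thm:main} holds with the same constant for every $\mathcal Y$.
In particular the upper bound does not deteriorate when the cut becomes tangent to the arctic curve, or when it enters the disordered region.

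\section{Surfaces between gentle barriers}\label{s:gentle}
We write $\preceq$ for stochastic domination.
The next two lemmas are proved in Section~\ref{s:lemmas}.
The martingale argument behind the second one is that of~\cite{CEP96}.

\begin{lemma}\label{lemma:monotone}
If $(\varphi,\psi)$ and $(\varphi',\psi')$ are pairs of barriers with $\varphi\le\varphi'$ and $\psi\le\psi'$, then $\mu^\lambda_{\varphi,\psi}\preceq\mu^\lambda_{\varphi',\psi'}$.
Under each of these measures, increasing events are positively correlated.
\end{lemma}

\begin{lemma}\label{lemma:azuma}
Let $\mu=\mu^\lambda_{\varphi,\psi}$ and $\|u-v\|=K\ge1$.
Then $\mu(h(u)\,|\,h(v)=z)-z$ is non-increasing in $z$.
The variable $\xi=h(u)-\mu(h(u)\,|\,h(v))$ satisfies
\begin{equation}
\mu(\xi^2)\le K,\qquad \mu(|\xi|\ge s)\le2e^{-s^2/(2K)}\quad\mbox{for }s>0.
\end{equation}
\end{lemma}

We say that $h$ is \emph{$K$-regular} if $h(u)-h(v)\le K-4$ whenever $\|u-v\|=K$.
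The use of this notion is the following.
\begin{equation}\label{nopath}
\parbox{0.85\textwidth}{If $h$ is $K$-regular and $h\le h'\le h+2$, then there is no lattice path with $K$ steps along which $h'$ is monotone.}
\end{equation}
Indeed, the heights at the ends of such a path would differ by $K$, which forces the ends to be at distance $K$.
But at that distance $h'$ varies by at most $K-2$.

\begin{proposition}\label{prop:regular}
Let $(\varphi,\psi)$ be a $\delta$-gentle pair of size $R$ and $\mu=\mu^\lambda_{\varphi,\psi}$.
Then
\begin{equation}\label{meanslope}
|\mu(h(u))-\mu(h(v))|\le(1-\delta)\|u-v\|+4\qquad\mbox{for all }u,v,
\end{equation}
and for every integer $K\ge16/\delta$,
\begin{equation}\label{defrho}
\mu(h\mbox{ is not $K$-regular})\le\rho:=560\,\delta^{-1}KR^2e^{-\delta^2K/128}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a=u-v$, and let $k$ be the smallest integer with $k\ge(1-\delta)\|a\|+2$ and $k\equiv\|a\|\pmod2$.
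The map $h\mapsto h(\cdot+a)-k$ sends $\mu$ to the tilted measure between the translated barriers.
By~\eqref{gentle} these lie below $\varphi$ and $\psi$ respectively.
Lemma~\ref{lemma:monotone} gives $\mu(h(u))-k\le\mu(h(v))$, and~\eqref{meanslope} follows.

Now let $\|u-v\|=K$ and put
\begin{equation}
H=h(u)-h(v),\qquad G=\mu(H\,|\,h(v)),\qquad \wt G=\mu(H\,|\,h(u)).
\end{equation}
By Lemma~\ref{lemma:azuma}, $G$ is a non-increasing function of $h(v)$ and $\wt G$ is a non-decreasing function of $h(u)$.
Moreover each of the events $|H-G|\ge s$ and $|H-\wt G|\ge s$ has probability at most $q=2e^{-s^2/(2K)}$.
The events
\begin{equation}
A=\{G\le\mu(H)+s\},\qquad B=\{\wt G\ge\mu(H)+3s\}
\end{equation}
are both increasing.
On $A\cap B$ we have $\wt G-G\ge2s$, so that $\mu(A)\mu(B)\le\mu(A\cap B)\le2q$.
Since $|G|\le K$ and $\mu(G)=\mu(H)$, Markov's inequality gives $\mu(A)\ge s/(2K+s)$.
Therefore
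\begin{equation}
\mu\big(H\ge\mu(H)+4s\big)\le q+\mu(B)\le q\,(3+4K/s).
\end{equation}
Take $s=\delta K/8$.
Then $\mu(H)+4s\le K-\delta K/2+4\le K-4$ by~\eqref{meanslope}, and hence $\mu(H>K-4)\le70\,\delta^{-1}e^{-\delta^2K/128}$.
If both $u$ and $v$ lie outside the square where the barriers may differ, then $H=\mu(H)\le K-4$ surely.
There are at most $8KR^2$ other ordered pairs, and a union bound gives~\eqref{defrho}.
\end{proof}

\section{The tower chain}\label{s:tower}

\subsubsection*{Towers and their drift}
For a height function $h$ define
\begin{equation}
\begin{aligned}
\alpha_h(v)&=\id\{h(v+e_1)=h(v+e_2)=h(v)+1\},\\
\beta_h(v)&=\id\{h(v-e_1)=h(v-e_2)=h(v)-1\}.
\end{aligned}
\end{equation}
We call $v$ an \emph{up-tip} of $h$ if $\alpha_h(v)=1$ and $\beta_h(v)=0$, and a \emph{down-tip} if $\beta_h(v)=1$ and $\alpha_h(v)=0$.
So at an up-tip, the neighbours $v+e_1$, $v+e_2$ and at least one of the other two are higher than $v$.
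For an up-tip and a down-tip respectively, set
\begin{equation}
h^{v,+}=h\vee\big(h(v)+2-\|\cdot-v\|\big),\qquad h^{v,-}=h\wedge\big(h(v)-2+\|\cdot-v\|\big).
\end{equation}
The \emph{tower} at $v$ is the set of sites where $h^{v,\pm}$ differs from $h$.
For $h\in\Omega(\varphi,\psi)$, an up-tip is \emph{admissible} if $h(v)<\psi(v)$, and a down-tip is admissible if $h(v)>\varphi(v)$.
This is equivalent to $h^{v,\pm}\in\Omega(\varphi,\psi)$, and then the tower is finite.

Let $v$ be an admissible up-tip.
A site $u$ is in its tower if and only if $h(u)=h(v)-\|u-v\|$, and in that case $h$ decreases along every shortest path from $v$ to $u$.
Since $v$ has at most one lower neighbour, the tower is a segment
\begin{equation}
\{v,\,v-e,\,\dots,\,w\},\qquad w=v-(n-1)e,\qquad e\in\{e_1,e_2\},
\end{equation}
along which $h$ decreases.
All neighbours of a site of the tower which are outside the tower are higher than that site.
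Two facts follow.
The tower can be raised by $n$ single flips in $\Omega(\varphi,\psi)$, performed in the order from $w$ to $v$.
Also, $w$ is a down-tip of $h^{v,+}$ with the same tower, and lowering it gives back $h$.
The map $h\mapsto-h(-\,\cdot)$ exchanges up-tips and down-tips, so the same statements hold with the roles reversed.

Let $\mathcal D(h)$ be the number of admissible up-tips minus the number of admissible down-tips.
The following lemma is a version, with towers in two directions only, of the contraction property found in~\cite{LRS01}.

\begin{lemma}\label{lemma:drift}
If $h\le h'$ in $\Omega(\varphi,\psi)$, then $\mathcal D(h')\le\mathcal D(h)$.
\end{lemma}

\begin{proof}
Let $U_h$ and $V_h$ be the indicator functions of the up-tips and of the down-tips.
Then $U_h-V_h=\alpha_h-\beta_h$.
On each unit square,
\begin{equation}
\alpha_h(v)-\beta_h(v+e_1+e_2)=\tfrac12\big(h(v+e_1)+h(v+e_2)-h(v)-h(v+e_1+e_2)\big).
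\end{equation}
Indeed, both sides vanish if $h(v+e_1)\ne h(v+e_2)$.
If both these heights equal $z$, then $2\alpha_h(v)=z-h(v)+1$ and $2\beta_h(v+e_1+e_2)=h(v+e_1+e_2)-z+1$.
Since $h'-h$ has finite support, summing over $v$ shows that $\sum_v[(U_{h'}-V_{h'})-(U_h-V_h)](v)=0$.
Hence
\begin{multline}
\mathcal D(h')-\mathcal D(h)=\sum_v\big[U_h\id_{h=\psi}-U_{h'}\id_{h'=\psi}\big](v)\\
+\sum_v\big[V_{h'}\id_{h'=\varphi}-V_h\id_{h=\varphi}\big](v).
\end{multline}
Suppose that $v$ is an up-tip of $h$ and $h(v)=\psi(v)$.
Then $h'(v)=h(v)$, and neighbours which are higher than $v$ for $h$ are higher for $h'$.
So $v$ is an up-tip of $h'$, and each term of the first sum is non-positive.
The second sum is treated in the same way.
\end{proof}

\subsubsection*{Definition of the chain}
Fix an integer $K\ge3$ and $\lambda\in[0,1/K]$, and let
\begin{equation}
r_n=\frac1{16\,n(2K-n)},\qquad 1\le n\le K.
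\end{equation}
This sequence is decreasing, and $r_ne^{\lambda n}\le1$.
One step of the \emph{tower chain with bias $\lambda$} on $\Omega(\varphi,\psi)$ is as follows.
Choose $\sigma$ uniformly in $\{0,\dots,2K-1\}^2$.
The \emph{windows} are the squares $\sigma+2Kz+\{1,\dots,2K-1\}^2$ with $z\in\Z^2$.
Independently in each window, choose a uniform site $v$, a uniform sign, and a uniform variable $\omega\in[0,1]$.
\begin{itemize}
\item For the sign $+$, replace $h$ by $h^{v,+}$ if $v$ is an admissible up-tip, its tower has $n\le K$ sites and lies in the window, and $\omega\le r_ne^{\lambda n}$.
\item For the sign $-$, replace $h$ by $h^{v,-}$ if $v$ is an admissible down-tip, its tower has $n\le K$ sites and lies in the window, and $\omega\le r_n$.
\end{itemize}
Different windows are separated by lines of sites which do not move, so their updates commute.
Each update is reversible with respect to $\mu^\lambda_{\varphi,\psi}$, hence so is the chain.

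A segment of $n\le K$ sites lies in a window for $(2K-1)(2K-n)$ of the $4K^2$ values of $\sigma$.
Thus, for $\lambda=0$, a given admissible tower of $n\le K$ sites is moved with probability $p/n$, where
\begin{equation}\label{defp}
p=\frac1{128K^2(2K-1)}\ge\frac1{256K^3}.
\end{equation}
It changes $|h|$ by $\pm n$.
So if all admissible towers of $h$ have at most $K$ sites, then
\begin{equation}\label{drift}
\mbox{the expected change of $|h|$ in one unbiased step is }p\,\mathcal D(h).
\end{equation}

\begin{lemma}\label{lemma:order}
Let $\varphi\le\varphi'$ and $\psi\le\psi'$.
Run the unbiased chain on $\Omega(\varphi,\psi)$ and the chain with bias $\lambda\ge0$ on $\Omega(\varphi',\psi')$ with the same random choices.
If their states satisfy $h\le h'$, then this remains true after each update of a window.
\end{lemma}

\begin{proof}
Suppose that the sign is $+$ and that $h$ moves to $h^{v,+}$.
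If $h'(v)\ge h(v)+2$, then $h^{v,+}\le h'$.
Otherwise $h'(v)=h(v)<\psi(v)\le\psi'(v)$, and $v$ is an admissible up-tip of $h'$.
Its tower for $h'$ is contained in its tower for $h$.
As $r_n$ is decreasing and $\lambda\ge0$, the move of $h'$ is accepted as well, and $h^{v,+}\le(h')^{v,+}$.
If $h$ does not move there is nothing to prove.
For the sign $-$ the same argument applies with the roles of $h$ and $h'$ exchanged.
\end{proof}

\subsubsection*{Comparison with the Glauber dynamics}
A \emph{cube} is a pair $(v,z)\in\Z^2\times\Z$ with $z\not\equiv v_1+v_2\pmod2$.
It labels the flip of $h(v)$ between $z-1$ and $z+1$.
For a set $S$ of cubes, let $P^S_t$ be the semigroup of the Glauber dynamics in which only flips with labels in $S$ are allowed.
Let $P_t$ be the full semigroup, and let $\langle\cdot,\cdot\rangle$ be the scalar product of the uniform measure.
The censoring inequality of~\cite{PW13} takes the following form, proved in Section~\ref{s:lemmas}.

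\begin{lemma}\label{lemma:censor}
The operators $P^S_t$ preserve increasing functions.
If $S\subseteq S'$ and $f,g$ are increasing, then $\langle g,P^{S'}_tf\rangle\le\langle g,P^S_tf\rangle$.
\end{lemma}

\begin{proposition}\label{prop:simulate}
Let $(X_j)$ be the unbiased tower chain on $\Omega(h^-,h^+)$ started from $h^+$.
For every initial state of the Glauber dynamics, every integer $J\ge0$ and every $t\ge JK^3$, we have $h_t\preceq X_J$.
\end{proposition}

\begin{proof}
Let $\tau=K^3$, and let $Q$ be the transition kernel of $(X_j)$.
The main point is to prove that
\begin{equation}\label{PQ}
\langle g,P_\tau f\rangle\le\langle g,Qf\rangle\qquad\mbox{for all increasing }f,g.
\end{equation}

First fix $\sigma$, a window $W$, and all heights outside $W$.
The remaining configurations are those between a pair of barriers.
On this set let $Q_W$ be the kernel of the update of $W$, and let $P^W_\tau$ be the Glauber semigroup.
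We show that
\begin{equation}\label{PQW}
\langle g,(1-Q_W)f\rangle\le\langle g,(1-P^W_\tau)f\rangle.
\end{equation}
A \emph{line} is a set of cubes $\ell=\{(b+je,z_0+j):1\le j\le2K-1\}$, where $e\in\{e_1,e_2\}$ and the sites $b+je$ form a row or a column of $W$.
The height at $b$ is fixed.
If a cube of $\ell$ can ever be flipped, then $h(b)-4K+3\le z_0\le h(b)-1$.
Taking parity into account, at most $8K^2$ lines contain such a cube.
Each tower move in $W$ is a succession of flips with labels in a single line.

The cubes $(v,z)\in\ell$ with $z<h(v)$ form an initial segment of $\ell$.
Therefore each communicating class of $P^\ell_t$ is a totally ordered set of $k\le2K$ states, on which $P^\ell_t$ is the simple random walk with jump rates $1$.
Write $f_i,g_i$ for the values of $f,g$ on such a class, and use the uniform measure on it.
Then
\begin{equation}\label{covclass}
\Cov(f,g)=\frac1{k^2}\sum_{i<j}(f_j-f_i)(g_j-g_i)\ge\frac{\osc f\,\osc g}{4K^2},
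\end{equation}
where $\osc f=\max f-\min f$.
For $k\ge2$ the spectral gap of the walk is $2-2\cos(\pi/k)\ge K^{-2}$.
Hence
\begin{equation}
\Cov(g,P^\ell_\tau f)\le\tfrac14e^{-K}\osc f\,\osc g\le K^2e^{-K}\Cov(f,g)\le\tfrac12\Cov(f,g).
\end{equation}
Let $c_\ell$ be the average of $\Cov(f,g)$ over the classes of $\ell$, weighted by their sizes.
By Lemma~\ref{lemma:censor},
\begin{equation}\label{cell}
\langle g,(1-P^W_\tau)f\rangle\ge\langle g,(1-P^\ell_\tau)f\rangle\ge\tfrac12c_\ell\qquad\mbox{for every line }\ell.
\end{equation}
On the other hand, $Q_W$ is symmetric and its off-diagonal entries are at most $q=r_1/(2(2K-1)^2)\le1/(32K^3)$.
By the identity in~\eqref{covclass}, the transitions within the classes of $\ell$ contribute at most $2Kq\,c_\ell\le c_\ell/(16K^2)$ to $\langle g,(1-Q_W)f\rangle$.
Summing over at most $8K^2$ lines and using~\eqref{cell} gives~\eqref{PQW}.

Next fix only $\sigma$ and the heights outside all windows.
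The state space is then a product over the windows.
The kernels $Q_W$ and $P^W_\tau$ are symmetric, act on the factor $W$ only, and preserve increasing functions by Lemmas~\ref{lemma:order} and~\ref{lemma:censor}.
Applying~\eqref{PQW} to one window at a time gives $\langle g,\prod_WP^W_\tau f\rangle\le\langle g,\prod_WQ_Wf\rangle$.
The product $\prod_WP^W_\tau$ is the Glauber dynamics with flips allowed only inside windows.
Averaging over the heights outside the windows, using Lemma~\ref{lemma:censor} once more, and averaging over $\sigma$, we obtain~\eqref{PQ}.

Finally, apply~\eqref{PQ} to the increasing functions $P_{i\tau}g$ and $Q^{J-i-1}f$ for $0\le i<J$.
This gives $\langle g,P_{J\tau}f\rangle\le\langle g,Q^Jf\rangle$.
With $g$ the indicator function of $h^+$, it reads $P_{J\tau}f(h^+)\le\E f(X_J)$.
Since $P_{J\tau}f$ is increasing, we have $P_tf\le P_{J\tau}f(h^+)$ everywhere for $t\ge J\tau$.
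\end{proof}

\section{Removing the excess height layer by layer}\label{s:layers}

\begin{proposition}[One layer]\label{prop:layer}
Let $(\varphi,\psi)$ be a $\delta$-gentle pair of size $R$ with $h^-\le\varphi$ and $h^+\le\psi$.
Let $K\ge16/\delta$ and $0<\lambda\le1/K$.
Let $(X_j)$ be the unbiased tower chain on $\Omega(h^-,h^+)$, and let $(Y_j)$ be the tower chain with bias $\lambda$ on $\Omega(\varphi,\psi)$.
Suppose that they use the same random choices, which are independent of $(X_0,Y_0)$, and that $Y_0$ has law $\mu^\lambda_{\varphi,\psi}$.
Then, with $\rho$ as in~\eqref{defrho} and $\gamma=\lambda/(512K^5)$,
\begin{equation}\label{layer}
\P(X_J\not\le Y_J)\le\P(X_0\not\le Y_0+2)+R^2\big(e^{-\gamma J}+\rho/\gamma\big).
\end{equation}
\end{proposition}

\begin{proof}
For a state $h\in\Omega(\varphi,\psi)$ at time $j$, let $h^\circ$ be the result of an \emph{unbiased} step in $\Omega(\varphi,\psi)$ made with the random choices of step $j+1$.
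Define a process in $\Omega(\varphi,\psi)$ by
\begin{equation}
Z_0=(X_0\vee Y_0)\wedge(Y_0+2),\qquad Z_{j+1}=Z_j^\circ\vee Y_{j+1}.
\end{equation}
The process $Y_j+2$ is the biased chain on $\Omega(\varphi+2,\psi+2)$ with the same random choices.
By Lemma~\ref{lemma:order} and induction,
\begin{equation}\label{sandwich}
Y_j\le Z_j\le Y_j+2\qquad\mbox{for all }j.
\end{equation}
For the same reason, $X_j\le Z_j$ for all $j$ on the event $X_0\le Y_0+2$.
Let $N_j=|Z_j|-|Y_j|$.
By~\eqref{sandwich} this is the number of sites where $Z_j$ and $Y_j$ differ, so $N_j\le R^2$.
It suffices to bound $\E N_J$ by the last term of~\eqref{layer}.

Condition on the past up to time $j$, and suppose that $Y_j$ is $K$-regular.
By~\eqref{nopath} and~\eqref{sandwich}, all admissible towers of $Y_j$ and of $Z_j$ have at most $K$ sites.
Hence~\eqref{drift} and Lemma~\ref{lemma:drift} give
\begin{equation}\label{unbiased}
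\E\big[\,|Z_j^\circ|-|Y_j^\circ|\ \big|\ \mbox{past}\big]=N_j+p\big(\mathcal D(Z_j)-\mathcal D(Y_j)\big)\le N_j.
\end{equation}
By Lemma~\ref{lemma:order} we have $Y_j^\circ\le Z_j^\circ$ and $Y_j^\circ\le Y_{j+1}$.
Therefore
\begin{equation}\label{gain}
N_{j+1}\le|Z_j^\circ|-|Y_j^\circ|-\#\big\{v:\ Y_{j+1}(v)>Y_j^\circ(v)\mbox{ and }Z_j^\circ(v)>Y_j^\circ(v)\big\}.
\end{equation}

Let $M$ be the set of local minima $v$ of $Y_j$ at which $Z_j(v)>Y_j(v)$.
Each $v\in M$ is an admissible up-tip of $Y_j$ whose tower is $\{v\}$.
With probability $p(e^\lambda-1)\ge p\lambda$, the site $v$ is chosen with the sign $+$ and with $r_1<\omega\le r_1e^\lambda$.
In that case $Y_{j+1}(v)=Y_j(v)+2$, while $Y_j^\circ(v)=Y_j(v)$ and $Z_j^\circ(v)\ge Z_j(v)$.
So $v$ is counted in~\eqref{gain}, and the conditional expectation of that count is at least $p\lambda\,\#M$.

To bound $\#M$ from below, start at a site where $Z_j>Y_j$, and move to a neighbour with a lower value of $Y_j$ for as long as possible.
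Each step lowers $Y_j$ by $1$ and lowers $Z_j$ by at most $1$, so the inequality $Z_j>Y_j$ persists.
By~\eqref{nopath} the walk ends in $M$ after at most $K-1$ steps.
A ball of radius $K-1$ has at most $2K^2$ sites, so $\#M\ge N_j/(2K^2)$.
Together with~\eqref{defp}, \eqref{unbiased} and~\eqref{gain}, this yields
\begin{equation}
\E[N_{j+1}\,|\,\mbox{past}]\le(1-\gamma)N_j\qquad\mbox{if $Y_j$ is $K$-regular}.
\end{equation}
The chain $(Y_j)$ is stationary, so $Y_j$ fails to be $K$-regular with probability at most $\rho$ by Proposition~\ref{prop:regular}.
Hence $\E N_{j+1}\le(1-\gamma)\E N_j+R^2\rho$.
Iterating this inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $K=\lceil A\log R\rceil$, where $A=A(\delta,D)$ is so large that $\rho\le R^{-D-8}$ for large $R$.
For large $R$ we also have $K\ge16/\delta$, $\lambda\le1/K$ and $1/\gamma\le R^3$.
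With $J=\lceil(D+4)\gamma^{-1}\log R\rceil$, the last term in~\eqref{layer} is at most $R^{-D-1}$.

Consider the floors
\begin{equation}
\varphi_k=\varphi\vee(\psi-2k),\qquad0\le k\le R.
\end{equation}
Each $(\varphi_k,\psi)$ is a $\delta$-gentle pair of size $R$, and $\varphi_k\ge h^-$.
Moreover $\varphi_0=\psi$, and $\varphi_R=\varphi$ because $\psi-\varphi\le2R$.
Write $\mu_k=\mu^\lambda_{\varphi_k,\psi}$.
Since $\varphi_k\le\varphi_{k+1}+2$, Lemma~\ref{lemma:monotone} shows that a sample of $\mu_k$ is stochastically dominated by a sample of $\mu_{k+1}$ raised by $2$.

Let $(X_j)$ be the unbiased tower chain started from $h^+$.
We claim that $X_{kJ}$ can be coupled with a sample $Y^{(k)}$ of $\mu_k$ so that
\begin{equation}
\P\big(X_{kJ}\not\le Y^{(k)}\big)\le kR^{-D-1}.
\end{equation}
For $k=0$ this holds because $h^+\le\psi$.
Given such a coupling for some $k<R$, extend it by a sample $Y_0$ of $\mu_{k+1}$ with $Y^{(k)}\le Y_0+2$.
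Proposition~\ref{prop:layer} for the pair $(\varphi_{k+1},\psi)$ then gives the claim for $k+1$.

Taking $k=R$ we get $\E f(X_{RJ})\le\mu^\lambda_{\varphi,\psi}(f)+R^{-D}$.
By Proposition~\ref{prop:simulate}, the same bound holds for $\E f(h_t)$ if $t\ge RJK^3$.
Finally $RJK^3\le CR\lambda^{-1}(\log R)^9$.
\end{proof}

\section{Asymptotics}\label{s:asymptotics}
To deduce Theorem~\ref{thm:main}, we need to know that a tilt $\lambda=\eta/L$ with small $\eta$ has little effect on the shape, uniformly in the gentle barriers.
Let
\begin{equation}
d(v)=\max\{0,\,14L-\|v\|_\infty\},\qquad\Sigma=[-14,14]^2.
\end{equation}
Let $\P_L$ be the uniform measure on the height functions which equal $\chi$ on $\{d=0\}$.
For a function $h$ on $\Z^2$, let $\wh h\in C(\Sigma)$ be given by $\wh h(x)=h(Lx)/L$, with bilinear interpolation.
Let $\mathcal A$ be the compact set of functions on $\Sigma$ which vanish on $\partial\Sigma$ and are $1$-Lipschitz for the $\ell^1$ norm.
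The following is the case of square ice with flat boundary values in Theorems~4.10 and~13.16 of~\cite{LaTa24}.
The corresponding statement for DWBC is spelled out in Theorem~2.6 of~\cite{BO26}.

\begin{theorem}[Lammers--Tassy]\label{thm:LT}
There is a continuous concave function $\mathsf e$ on $[-1,1]^2$, strictly concave on $(-1,1)^2$, with the following property.
Under $\P_L$, the function $\wh h$ satisfies a large deviation principle in $C(\Sigma)$ with speed $L^2$ and good rate function
\begin{equation}
I(f)=\max_{g\in\mathcal A}\int_\Sigma\mathsf e(\nabla g)-\int_\Sigma\mathsf e(\nabla f)\quad\mbox{for }f\in\mathcal A,\qquad I=\infty\mbox{ otherwise}.
\end{equation}
\end{theorem}

Let $\mathcal B(\delta,L)$ be the set of $\delta$-gentle pairs $(\varphi,\psi)$ such that
\begin{equation}\label{thick}
\varphi=\psi=\chi\mbox{ on }\{d=0\},\qquad\psi-\varphi\ge\min\{\delta L,d/4\}-2.
\end{equation}

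\begin{proposition}\label{prop:concentration}
For each $\delta\in(0,1)$ there is $c>0$ such that, for all large $L$ and all $(\varphi,\psi)\in\mathcal B(\delta,L)$, the measure $\mu=\mu^0_{\varphi,\psi}$ satisfies
\begin{equation}\label{conc}
\mu\big(\|h-\mu(h)\|_\infty>\delta L\big)\le e^{-cL^2}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose not.
Then along some sequence $L\to\infty$ there are pairs in $\mathcal B(\delta,L)$ for which the left-hand side of~\eqref{conc} is $e^{-o(L^2)}$.
Passing to a subsequence, the rescaled functions $\varphi$, $\psi$ and $\mu(h)$ converge uniformly to some $\varphi_*,\psi_*,f_*\in\mathcal A$.
By~\eqref{meanslope}, $f_*$ is $(1-\delta)$-Lipschitz.
Let $\mathcal K=\{f\in\mathcal A:\varphi_*\le f\le\psi_*\}$, and let $\mathcal M$ be the compact set of minimizers of $I$ on $\mathcal K$.

We first show that
\begin{equation}\label{ldplower}
\liminf L^{-2}\log\P_L\big(\Omega(\varphi,\psi)\big)\ge-\min_{\mathcal K}I.
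\end{equation}
Take $f\in\mathcal M$ and a small $s>0$, and let $f_s=(1-s)f+s(\varphi_*+\psi_*)/2$.
Since $I$ is convex and bounded on $\mathcal A$, we have $I(f_s)\le I(f)+Cs$.
By~\eqref{thick}, $f_s$ is bounded away from both $\varphi_*$ and $\psi_*$ at the points at distance at least $s$ from $\partial\Sigma$.
So there is an open ball $\mathcal O$ around $f_s$ such that, for large $L$, every $h$ with $\wh h\in\mathcal O$ satisfies $\varphi\le h\le\psi$ on $\{d\ge sL\}$.
For such $h$, the map $h\mapsto(h\vee\varphi)\wedge\psi\in\Omega(\varphi,\psi)$ changes only heights at the at most $CsL^2$ sites with $0<d<sL$.
Each height has two possible values given that of its left neighbour, so this map is at most $2^{CsL^2}$-to-one.
The large deviation lower bound for $\mathcal O$, followed by $s\to0$, gives~\eqref{ldplower}.

Let $\mathcal U$ be an open neighbourhood of $\mathcal M$.
Because $I$ is a good rate function, there is a closed neighbourhood $\mathcal K'$ of $\mathcal K$ with $\inf_{\mathcal K'\setminus\mathcal U}I>\min_{\mathcal K}I$.
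For large $L$, all $h\in\Omega(\varphi,\psi)$ have $\wh h\in\mathcal K'$.
As $\mu$ is $\P_L$ conditioned on $\Omega(\varphi,\psi)$, the large deviation upper bound and~\eqref{ldplower} give
\begin{equation}\label{nearM}
\mu(\wh h\notin\mathcal U)\le e^{-c(\mathcal U)L^2}
\end{equation}
for some $c(\mathcal U)>0$ and all large $L$.

Every site is within distance $14L$ of a site whose height is fixed.
So Lemma~\ref{lemma:azuma} and a union bound show that $\wh h\to f_*$ in $\mu$-probability.
With~\eqref{nearM} this forces $f_*\in\mathcal M$.
If $f\in\mathcal M$, then $(f+f_*)/2\in\mathcal K$, and by concavity $\mathsf e$ must be affine on the segment $[\nabla f(x),\nabla f_*(x)]$ for almost every $x$.
Since $\nabla f_*(x)\in(-1,1)^2$, strict concavity implies that the segment is a point.
Thus $\mathcal M=\{f_*\}$.
Now~\eqref{nearM}, with $\mathcal U$ the ball of radius $\delta/2$ around $f_*$, contradicts the choice of the sequence.
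\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\varepsilon/11$, and let $L$ be large.
By the symmetry $h\mapsto-h$, it is enough to bound the probability that $h_t\not\le m+\varepsilon L$ by $L^{-D}/2$.

\emph{Normalization.}
After a translation and the addition of a constant, we may assume that the barriers agree outside $\{1,\dots,L\}^2$ and that $h^\pm(0)=2L+2$.
Then $\chi\le h^\pm\le4L+4$ on $\{0,\dots,L+1\}^2$, and only the values on this square affect the dynamics.
Replacing $h^\pm$ by $\big(h^\pm\wedge(6L+6-\|\cdot\|)\big)\vee\chi$ does not change them.
So we may also assume that
\begin{equation}\label{bounded}
0\le h^-\le m\le h^+\le\max\{1,\,7L-\|\cdot\|\}\qquad\mbox{on }\Z^2.
\end{equation}

\emph{Gentle barriers.}
Define
\begin{equation}
F=\min\{(1-\delta)m+7\delta L,\ d/2\},\qquad G=\min\{(1-\delta)h^++8\delta L,\ (1-\delta)d\}.
\end{equation}
Both functions are $(1-\delta)$-Lipschitz and vanish on $\{d=0\}$.
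By~\eqref{bounded} they satisfy
\begin{equation}
m-1\le F\le m+7\delta L,\qquad h^+-1\le G\le h^++8\delta L,\qquad G-F\ge\min\{\delta L,d/4\}.
\end{equation}
Let $\varphi(v)$ and $\psi(v)$ be the smallest integers with the parity of $v_1+v_2$ which are at least $F(v)$ and $G(v)$ respectively.
At neighbouring sites the values of $\varphi$ differ by an odd number smaller than $3$, and likewise for $\psi$, so these are height functions.
The pair $(\varphi,\psi)$ has size $R=28L$ and belongs to $\mathcal B(\delta,L)$.
By parity, $h^-\le\varphi$ and $h^+\le\psi$.

\emph{The shape between the gentle barriers.}
Choose an even integer $k$ with $8\delta L+2\le k\le9\delta L$.
Then $\psi\le h^++k$ and $\varphi\le m+k-\delta L$.
By Lemma~\ref{lemma:monotone}, $\mu=\mu^0_{\varphi,\psi}$ is dominated by the uniform measure on $\Omega(\varphi\vee(h^-+k),h^++k)$.
The latter is the law of $h+k$ under $\pi$ conditioned on $\{h\ge\varphi-k\}$.
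This event contains $\{h\ge m-\delta L\}$, so its probability is at least $1/2$ by Lemma~\ref{lemma:azuma} and a union bound.
The same lemma gives $\pi(|h(v)-m(v)|)\le\sqrt L$.
Consequently
\begin{equation}
\mu(h)\le m+k+2\sqrt L\le m+10\delta L.
\end{equation}
By Proposition~\ref{prop:concentration}, the increasing event $E=\{h\not\le m+\varepsilon L\}$ has $\mu(E)\le e^{-cL^2}$, where $c$ depends only on $\varepsilon$.

\emph{Conclusion.}
On $\Omega(\varphi,\psi)$ we have $0\le|h|\le R^3$, so the density of $\mu^\lambda_{\varphi,\psi}$ with respect to $\mu$ is at most $e^{\lambda R^3}$.
For $\lambda=cL^2/(2R^3)$, which is of order $1/L$, this gives $\mu^\lambda_{\varphi,\psi}(E)\le e^{-cL^2/2}$.
Theorem~\ref{thm:comparison} with $f=\id_E$ now yields
\begin{equation}
\P(h_t\in E)\le e^{-cL^2/2}+R^{-D}\le L^{-D}/2\qquad\mbox{for }t\ge CL^2(\log L)^9.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
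We use the forward--backward martingale decomposition of~\cite{LZ88}.
First let the chain be stationary, with generator $\mathcal G$.
For a site $v$, let $f_v(h)$ be the sum of $h(u)$ over $\|u-v\|\le\varepsilon L/4$.
The martingale
\begin{equation}
M_t=f_v(h_t)-f_v(h_0)-\int_0^t\mathcal Gf_v(h_s)\,\d s
\end{equation}
has jumps of size $2$, at total rate at most $L^2$.
Since $e^x-1-x\le x^2$ for $|x|\le1$, we have $\E e^{\theta M_t}\le e^{4\theta^2L^2t}$ for $|\theta|\le1/2$.
Let $M_t'$ be the same functional of the path reversed on $[0,t]$.
It has the same law as $M_t$, and $f_v(h_t)-f_v(h_0)=(M_t-M_t')/2$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{expmoment}
\E e^{\theta(f_v(h_t)-f_v(h_0))}\le e^{4\theta^2L^2t}.
\end{equation}
The function $h_t-h_0$ is $2$-Lipschitz, and a ball of radius $r$ has at least $r^2$ sites.
So $|h_t(v)-h_0(v)|\ge\varepsilon L$ implies $|f_v(h_t)-f_v(h_0)|\ge\varepsilon^3L^3/32$.
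Take $\theta=\pm128/(\varepsilon^3L)$ in~\eqref{expmoment}.
For $t\le2^{-16}\varepsilon^6L^2$, a union bound over $v$ shows that $\|h_t-h_0\|_\infty\ge\varepsilon L$ has stationary probability at most $2L^2e^{-3L^2}$.
There are at most $2^{L^2}$ states, so for a fixed initial state the probability is at most $2^{L^2+1}L^2e^{-3L^2}\le e^{-L^2}$.
\end{proof}

\section{Proof of lemmas}\label{s:lemmas}

\begin{proof}[Proof of Lemma~\ref{lemma:monotone}]
Consider the single-flip dynamics on $\Omega(\varphi,\psi)$ with rate $e^\lambda$ for upward flips and rate $1$ for downward flips.
It is reversible for $\mu^\lambda_{\varphi,\psi}$.
It is irreducible, because if $h\ne\varphi$, then a site which maximizes $h$ on $\{h>\varphi\}$ is a local maximum of $h$ and can be lowered.

Run the chains for the two pairs with the same clocks, from $\varphi\le\varphi'$.
A flip at $v$ can destroy the order $h\le h'$ only if $h(v)=h'(v)$.
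If in this situation $h$ can flip up, then $v$ is a local minimum of $h$, hence of $h'$, and $h'(v)<\psi(v)\le\psi'(v)$.
So $h'$ flips up too.
In the same way, if $h'$ flips down then so does $h$.
The order is therefore preserved, and letting time tend to infinity gives the domination.

The set $\Omega(\varphi,\psi)$ is a finite distributive lattice and $|h\vee h'|+|h\wedge h'|=|h|+|h'|$.
So the last statement is the FKG inequality~\cite{FKG71}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:azuma}]
Conditioning $\mu$ on an event $\{h(v_i)=z_i,\ 0\le i\le j\}$ of positive probability gives the tilted measure between
\begin{equation}
\varphi\vee\max_i\big(z_i-\|\cdot-v_i\|\big)\qquad\mbox{and}\qquad\psi\wedge\min_i\big(z_i+\|\cdot-v_i\|\big).
\end{equation}
Raising one $z_i$ by $2$ raises both barriers pointwise by an amount in $[0,2]$.
By Lemma~\ref{lemma:monotone} and invariance under adding $2$, it raises the conditional mean of $h(u)$ by an amount in $[0,2]$.
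The possible values of $h(v)$ are $\varphi(v),\varphi(v)+2,\dots,\psi(v)$, so the first statement follows.

Now reveal the heights along a shortest path $v=v_0,\dots,v_K=u$.
Given the earlier ones, each new height has at most two possible values, and they differ by $2$.
Thus $\xi$ is a sum of $K$ martingale increments, each of which lies, conditionally on the past, in an interval of length $2$.
This gives the variance bound, and the tail bound is the Azuma--Hoeffding inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:censor}]
In the coupling used for Lemma~\ref{lemma:monotone}, two flips in the same direction at a site where $h(v)=h'(v)$ have the same label.
So the coupling still preserves the order when only labels in $S$ are allowed, and $P^S_t$ preserves increasing functions.

Let $\mathcal G^S$ be the generator of $P^S_t$, and let $n$ be the number of states.
For increasing $f,g$ we have
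\begin{equation}
\langle g,(\mathcal G^{S'}-\mathcal G^S)f\rangle=-\frac1n\sum\big(g(h')-g(h)\big)\big(f(h')-f(h)\big)\le0,
\end{equation}
where the sum is over the upward flips $h\to h'$ with labels in $S'\setminus S$.
Therefore
\begin{equation}
\frac{\d}{\d s}\big\langle P^{S'}_sg,P^S_{t-s}f\big\rangle=\big\langle P^{S'}_sg,(\mathcal G^{S'}-\mathcal G^S)P^S_{t-s}f\big\rangle\le0.
\end{equation}
Comparing $s=0$ with $s=t$ proves the lemma.
\end{proof}

\end{document}
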